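\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[Simultaneous embeddings and the Kurosh problem]{Simultaneous embeddings and the Kurosh problem for simple algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By a theorem of Cohn \cite{C}, any two division rings over a field $F$ lie in a common division ring, but his construction preserves none of their finiteness. Small asked whether two division algebras, each finite dimensional over its center, lie in a third such algebra. Rowen and Saltman \cite{RS} showed that they do when the centers are finitely generated over a common prime or algebraically closed field, and that in general they need not. To embed all finite dimensional division algebras over $F$ at once, one must usually give up finite dimension. One can still ask that the common overring be simple, finitely generated, algebraic over $F$, and of slow growth. Whether such an algebra can be infinite dimensional at all is the Kurosh problem for simple algebras.

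Golod \cite{G} constructed finitely generated, infinite dimensional algebraic algebras over every field, and Bell and Small \cite{BS} constructed primitive ones. The sharper results concern countable fields. Over these, Smoktunowicz \cite{Sm1} found a simple nil algebra, which necessarily is not finitely generated. Lenagan and Smoktunowicz \cite{LS} answered another question of Small with a finitely generated, infinite dimensional nil algebra of finite Gelfand--Kirillov (GK) dimension. The bound was lowered to $3$ in \cite{LSY}, and there are primitive algebraic examples of GK dimension at most $6$ \cite{BSS}. Very recently a countable division ring of characteristic zero was shown to be a counterexample to the Kurosh problem \cite{O}.

The uncountable case is more rigid, because there the degrees of the elements of an algebraic algebra are bounded on each finite dimensional subspace \cite{A}. The best result we know there is that of Bell and Young \cite{BY}, who achieve any prescribed superpolynomial bound on the growth. To our knowledge, no simple counterexample was known over an uncountable or algebraically closed field, none of finite GK dimension over an uncountable field, and none of GK dimension $2$ over any field. See \cite{Sm2} for a survey of such questions.

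We settle all three, over every field $F$. The first section gives a $2$-generated nil algebra of GK dimension $2$, the least possible value (Theorem~\ref{nil}). The second gives a $2$-generated, infinite dimensional, central \emph{simple} algebraic algebra of GK dimension $2$, which contains every finite dimensional division algebra over $F$ (Theorem~\ref{main}). This algebra has zero divisors, so we do not settle the Kurosh problem for division algebras with uncountable center.

Both algebras come from substituting matrices for the generators infinitely often. Recursions of this kind appear in the work of Sidki \cite{Si} and Bartholdi \cite{B}. The matrices are Sch\"utzenberger's linear representation of a noncommutative polynomial \cite{Sch}, and the idea of keeping the growth down by imposing relations in widely separated degrees comes from \cite{LS}. What is new is that the polynomial represented is an identity of $s\times s$ matrices. One substitution then makes \emph{every} linear $s\times s$ matrix algebraic, so the size of $F$ plays no role.

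\section{A nil counterexample}

Throughout, $F$ is an arbitrary field, $R=F\langle x,y\rangle$ is the free algebra with $1$, and $R^+$ is the ideal generated by $x$ and $y$.

We first describe a single substitution. Fix $\varepsilon\in\{0,1\}$ and integers
$$2\le m\le\lambda\le t\le 2\lambda .$$
Put $b_i=x^{\lambda+i}y$ for $1\le i\le m$, and
$$P=y^2\Big(\sum_{\sigma\in S_m}\sgn(\sigma)\,b_{\sigma(1)}\cdots b_{\sigma(m)}\Big)x^t .$$
This polynomial is homogeneous and has $m!$ distinct monomials. Its degree $L=2+m(\lambda+1)+m(m+1)/2+t$ satisfies
\begin{equation}\label{L}
\lambda\le L,\qquad L+2\le 5m\lambda .
\end{equation}
The middle factor is multilinear and alternating in the $b_i$. Hence $P$ vanishes on $M_s(\Lambda)$ for every commutative $F$-algebra $\Lambda$, provided $s^2<m$.

For a word $u$, let $f\mapsto u^{-1}f$ be the linear map on $R$ which sends the word $uv$ to $v$ and kills the words not beginning with $u$. Let $W$ be the span of all $u^{-1}P$. This is a graded space. Its component of degree $L$ is spanned by $P$, and its component of degree $0$ by the empty word. As vectors of $W$, we call these two elements $p$ and $e$. Adjoin a vector $e'$ of degree $-1$, and set
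$$V=W\oplus Fe',\qquad r=\dim V .$$
Only prefixes $u$ of monomials of $P$ contribute to $W$, so
\begin{equation}\label{r}
r\le m!\,(L+1)+1\le 2\,m!\,L .
\end{equation}
Replacing $t$ by $t+1$ replaces $W$ by $Wx\oplus F$, and so increases $r$ by exactly $1$.

Fix a homogeneous basis of $V$ containing $p$, $e$ and $e'$. Matrices act on the right, and $E_{v,v'}$ is the matrix unit sending the basis vector $v$ to $v'$. Define $B_x,B_y\in M_r(F)$ as follows. If $v$ is homogeneous of positive degree and $a\in\{x,y\}$, then $vB_a=a^{-1}v$. Moreover
$$eB_x=0,\qquad eB_y=e',\qquad e'B_x=e'B_y=0 .$$
Each $B_a$ lowers degrees by $1$. For a word $u$, write $B_u$ for the corresponding product. The $(p,e)$ entry of $B_u$ is the coefficient of $u$ in $P$, and the $(p,e')$ entry is the coefficient of $u$ in $Py$. Finally, put
$$C_x=xE_{e,p}+yE_{e',p},\qquad C_y=\varepsilon E_{e',p},$$
and define a homomorphism
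$$\varphi:R\to M_r(R),\qquad \varphi(x)=B_x+C_x,\quad \varphi(y)=B_y+C_y .$$
We apply $\varphi$ to matrices entrywise, and also after extending scalars. The point of the construction is the next lemma.

\begin{lem}\label{key}
Let $K/F$ be a field extension, and let $T=a_0+a_1x+a_2y$, where $a_i\in M_s(K)$ and $s^2<m$. Then $\varphi(T)$ is algebraic over $K$. If $a_0$ is nilpotent, then so is $\varphi(T)$.
\end{lem}

\begin{proof}
Write $\varphi(T)=T_0+T_1$, where
$$T_0=a_0\otimes 1+a_1\otimes B_x+a_2\otimes B_y,\qquad T_1=a_1\otimes C_x+a_2\otimes C_y .$$
We view these as $r\times r$ arrays of $s\times s$ blocks. In $M_s(K[[z]])$ put $g=(1-za_0)^{-1}$, $\bar x=zga_1$ and $\bar y=zga_2$. Then
$$(1-zT_0)^{-1}=(1-\bar x\otimes B_x-\bar y\otimes B_y)^{-1}(g\otimes1)=\sum_u u(\bar x,\bar y)\,g\otimes B_u .$$
The $(p,e)$ block of this matrix is $P(\bar x,\bar y)g$, and the $(p,e')$ block is $P(\bar x,\bar y)\bar yg$. Both vanish, since $s^2<m$. The nonzero blocks of $T_1$ lie in positions $(e,p)$ and $(e',p)$. Therefore $T_1(1-zT_0)^{-1}T_1=0$, that is,
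\begin{equation}\label{zero}
T_1T_0^kT_1=0\qquad\text{for all }k\ge0 .
\end{equation}

Let $\chi$ be the characteristic polynomial of $T_0\in M_{sr}(K)$. By \eqref{zero} and the Cayley--Hamilton theorem, $\chi(T_0+T_1)$ is a $K$-linear combination of products $T_0^iT_1T_0^j$. By \eqref{zero} again, $\chi(T_0+T_1)^2=0$.

The matrix $T_0$ is block triangular, with all diagonal blocks equal to $a_0$. So if $a_0$ is nilpotent, then $\chi$ is a power of the variable.
\end{proof}

Lemma~\ref{key} only handles linear matrices. The first part of the next lemma shows that every matrix becomes linear after enough substitutions, and the second part will control the growth. Set
$$\kappa=46\,m\,(m!)^2 .$$
By \eqref{r}, we have $r^2\le\kappa L^2$.

\begin{lem}\label{words}
Let $n\ge1$.
\begin{enumerate}
\item If $f\in R$ has degree at most $n$, then the entries of $\varphi(f)$ have degree at most $\lceil n/L\rceil$.
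\item The number of words $u$ of length at most $n$ with $\varphi(u)\ne0$ is at most $13n^2$ if $n\le\lambda$, and at most $\kappa n^2$ if $n\le L$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the words $wx$, $wyx$ and $wyy$, where $w$ is a monomial of $P$, \emph{loops}. There are $3\,m!$ loops, each of length $L+1$ or $L+2$. Expand $\varphi(u)$ into products of $B$'s and $C$'s. From the definitions:
\begin{itemize}
\item if $C_aB_vC_b\ne0$, then $vb$ is a loop;
\item if $B_vC_b\ne0$, then $vb$ is a suffix of a loop;
\item if $C_aB_v\ne0$, then $v$ is a prefix of a loop;
\item if $B_v\neq0$, then $v$ is a subword of a loop.
\end{itemize}
Thus in a nonzero product, the positions of any two $C$'s differ by more than $L$. This gives (1). It also follows that $\varphi(u)\ne0$ only when $u$ is a subword of a product of loops.

In a product of loops, the letters $y$ occur in clusters
$$y,\qquad yy,\qquad yxyy,\qquad yyyy,$$
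separated by at least $\lambda$ consecutive letters $x$. A subword of length $\ell$, with $1\le\ell\le\lambda$, meets at most one cluster. There are at most $\ell+|c|-1$ such subwords meeting a cluster of the form $c$. Counting also $x^\ell$, we get at most $4\ell+8\le12\ell$ subwords of length $\ell$. Including the empty word, the total for $n\le\lambda$ is at most $1+6n(n+1)\le13n^2$. Note that $13\le\kappa$.

Now let $\lambda<n\le L$. A subword of length at most $n$ is determined by its length, a pair of consecutive loops, and a starting position in the first of them. By \eqref{L}, the total is at most
$$1+n\,(3\,m!)^2(L+2)\le 1+45\,m\,(m!)^2\lambda n\le\kappa n^2 .\qedhere$$
\end{proof}

We must also know that $\varphi$ does not kill too much. From now on, $w$ denotes the monomial $y^2b_1\cdots b_mx^t$ of $P$.

\begin{lem}\label{hub}
\begin{enumerate}
\item We have $\varphi(w)=E_{p,e}$, and hence
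$$\varphi(wx)=xE_{p,p},\qquad \varphi(wyx)=yE_{p,p},\qquad \varphi(wyy)=\varepsilon E_{p,p}.$$
\item If $f\in R$ is nonzero of degree at most $1$, then some entry of $\varphi(f)$ is a nonzero scalar.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The word $w$ begins with $yyx$. We check that $\varphi(yyx)$ kills every basis vector other than $p$.

A homogeneous vector of degree strictly between $0$ and $L$ is a combination of proper nonempty suffixes of monomials of $P$. Such a suffix either begins with $x$ or begins with $yx$. So the vector is killed by $\varphi(yy)$. Also $e\,\varphi(yy)=\varepsilon p$ and $e'\varphi(yy)=\varepsilon\, y^{-1}P$. Both are killed by $\varphi(x)$, because every monomial of $P$ begins with $yy$.

Starting from $p$, no $C$ can act during the first $L$ steps. Hence $p\,\varphi(w)=w^{-1}P=e$. The three formulas now follow from the definitions.

(2) Write $f=\alpha+\beta x+\gamma y$ and $v=(yy)^{-1}P$. Then
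$$p\,\varphi(f)=\alpha p+\gamma\, y^{-1}P,\qquad v\,\varphi(f)=\alpha v+\beta\, x^{-1}v ,$$
and these are not both zero. So some row of $\varphi(f)$ indexed by a vector of positive degree is nonzero. All entries in such a row are scalars.
\end{proof}

We now iterate. Fix $\varepsilon$, and fix any function $\omega(n)\ge1$ tending to infinity. We choose substitutions $\varphi_1,\varphi_2,\dots$, and attach the subscript $j$ to the data of $\varphi_j$. Put
$$n_j=r_1\cdots r_j,\qquad D_j=L_1\cdots L_j,\qquad K_j=\kappa_1\cdots\kappa_j ,$$
with $n_0=D_0=K_0=1$. At step $j$ make the following choices, in this order.
\begin{enumerate}
\item[(a)] Take $m_j>(j\,n_{j-1})^2$. This determines $\kappa_j$.
\item[(b)] Take $\lambda_j\ge m_j$ so large that $\omega(n)\ge K_j$ for all $n\ge\lambda_j$.
\item[(c)] Take $t_j$ with $\lambda_j\le t_j<\lambda_j+j$ so that $j$ divides $r_j$.
\end{enumerate}
Choice (c) is possible because $r$ increases with $t$ in steps of $1$. Let
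$$\Phi_j=\varphi_j\circ\dots\circ\varphi_1:R\to M_{n_j}(R),$$
with $\Phi_0$ the identity. The kernels $I_j$ of the $\Phi_j$ form an increasing chain of proper ideals. Define
$$A_\varepsilon=R\Big/\bigcup_j I_j .$$
Let $\gamma(n)$ be the dimension of the subspace of $A_\varepsilon$ spanned by the words of length at most $n$. By Lemma~\ref{words}(1),
\begin{equation}\label{deg}
\deg f\le n\ \Longrightarrow\ \text{the entries of $\Phi_j(f)$ have degree at most }\lceil n/D_j\rceil .
\end{equation}

\begin{proposition}\label{alg}
For every field extension $K/F$ and every $q\ge1$, the algebra $M_q(A_\varepsilon\otimes_FK)$ is algebraic over $K$. Furthermore,
$$\gamma(n)\le52\,n^2\,\omega(n)\qquad\text{for all }n\ge1 .$$
\end{proposition}

\begin{proof}
Let $f$ be a $q\times q$ matrix over $K\langle x,y\rangle$. By \eqref{deg}, there is $j\ge q$ such that the entries of $T=\Phi_{j-1}(f)$ have degree at most $1$. The size of $T$ is $s=qn_{j-1}$, and $s^2<m_j$ by (a). By Lemma~\ref{key}, $\Phi_j(h(f))=0$ for some nonzero polynomial $h$ over $K$. So $h(f)$ has entries in $I_j\otimes K$, which proves the first assertion.

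Given $n$, choose $j$ with $D_{j-1}\le n<D_j$, and put $k=\lceil n/D_{j-1}\rceil$. Then $k\le L_j$ and $k\le2n/D_{j-1}$. By \eqref{deg}, $\Phi_{j-1}$ sends the words of length at most $n$ to matrices whose entries are combinations of words of length at most $k$. Apply $\varphi_j$ and use Lemma~\ref{words}(2). Since $n_{j-1}^2\le K_{j-1}D_{j-1}^2$, we obtain
$$\gamma(n)\le n_{j-1}^2\,c\,k^2\le4c\,K_{j-1}\,n^2,$$
where $c=13$ if $k\le\lambda_j$, and $c=\kappa_j$ otherwise.

In the second case $n\ge k>\lambda_j$, so $cK_{j-1}=K_j\le\omega(n)$ by (b). In the first case it suffices to see that $K_{j-1}\le\omega(n)$. This is clear for $j=1$. For $j>1$ it follows from (b), as $n\ge L_{j-1}\ge\lambda_{j-1}$.
\end{proof}

\begin{rem}\label{gap}
A finitely generated algebra of GK dimension less than $2$ has GK dimension at most $1$, by Bergman's gap theorem \cite{KL}. It then satisfies a polynomial identity \cite{SSW}. If it is also algebraic, it is finite dimensional \cite{K}. Thus a counterexample to the Kurosh problem has GK dimension at least $2$. A counterexample whose growth satisfies the bound of Proposition~\ref{alg} with $\omega(n)=1+\log n$ has GK dimension exactly $2$.
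\end{rem}

\begin{thm}\label{nil}
Let $F$ be any field, and let $\omega(n)\ge1$ tend to infinity. There is an infinite dimensional $F$-algebra $N$, generated by two elements, such that $M_q(N\otimes_FK)$ is nil for every $q$ and every field extension $K/F$, and whose growth is at most $52\,n^2\omega(n)$. In particular, over every field there is a finitely generated nil algebra of GK dimension $2$.
\end{thm}

\begin{proof}
Take $\varepsilon=0$, and let $N$ be the image of $R^+$ in $A_0$.

Consider a square matrix $f=\sum_uf_uu$ over $K\langle x,y\rangle$, with coefficient matrices $f_u$ over $K$. As $\varepsilon=0$, the constant term of $\varphi_j(f)$ is $\sum_uf_u\otimes B_u$. This is block triangular, and its diagonal blocks equal the constant term of $f$. So each $\varphi_j$ preserves the property of having a nilpotent constant term. Hence, if $f$ has entries in $R^+\otimes K$, the matrix $T$ in the proof of Proposition~\ref{alg} has a nilpotent constant term. By Lemma~\ref{key}, $f$ is nilpotent in $M_q(N\otimes K)$.

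A finite dimensional nil algebra is nilpotent, so it remains to find arbitrarily long words which are nonzero in $N$. Let $\theta_j$ be the substitution $x\mapsto w_jx$, $y\mapsto w_jyx$. By Lemma~\ref{hub}(1), $\varphi_j(\theta_j(u))=uE_{p,p}$ for every nonempty word $u$. Therefore the word
$$u_j=\theta_1(\theta_2(\cdots\theta_j(x)\cdots)),$$
which has length at least $D_j$, is sent by $\Phi_j$ to $x$ times a matrix unit. By Lemma~\ref{hub}(2), some entry of $\Phi_{j+1}(u_j)$ is a nonzero scalar. No later substitution can kill such a matrix, so $u_j\ne0$ in $N$.

The growth bound is given by Proposition~\ref{alg}, and the last assertion follows from Remark~\ref{gap}.
\end{proof}

\section{A simple algebra containing all the division algebras}

In this section $\varepsilon=1$. Changing this one matrix entry makes the substitutions surjective.

\begin{lem}\label{onto}
If $\varepsilon=1$, then $\varphi(R)=M_r(R)$.
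\end{lem}

\begin{proof}
By Lemma~\ref{hub}(1), the image contains $E_{p,p}$, $xE_{p,p}$ and $yE_{p,p}$. So it suffices to show that it contains $E_{p,v}$ and $E_{v,p}$ for every basis vector $v$.

Let $u$ be a word of length at most $L$. The matrix $E_{p,p}\varphi(u)$ has the scalar vector $u^{-1}P$ as row $p$, and is zero elsewhere. These vectors span $W$. Also $\varphi(wy)=E_{p,e'}$. Thus all the $E_{p,v}$ are in the image.

Next, $\varphi(y)E_{p,p}=E_{e',p}$ and $\varphi(yy)E_{p,p}=E_{e,p}$. Consequently
$$\varphi(uyy)E_{p,p}=\varphi(u)E_{e,p}=B_uE_{e,p}.$$
The second equality holds because, in the expansion of $\varphi(u)$, the last $C$ of any term is followed by fewer than $L$ factors $B$, so that the term has zero column $e$. The matrix $B_uE_{e,p}$ kills $e'$, and it sends $v\in W$ to $p$ times the coefficient of $u$ in $v$. As $u$ varies, these coefficient functionals span the dual of $W$. Thus all the $E_{v,p}$ are in the image.
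\end{proof}

Write $A=A_1$. By Lemma~\ref{onto} each $\Phi_j$ is surjective. So $R/I_j\cong M_{n_j}(R)$, and $A$ is the direct limit of the algebras $M_{n_j}(R)$ along the maps $\varphi_{j+1}$. These maps restrict to the usual unital embeddings of the matrices with entries in $F$. Hence $A$ contains, with the same $1$, the algebra
$$U=\bigcup_jM_{n_j}(F).$$
By (c), $j!$ divides $n_j$.

Call a division algebra over $F$ \emph{locally finite} if each finite subset generates a finite dimensional $F$-subalgebra. Here $F$ is central, but need not be the whole center. The next lemma is standard.

\begin{lem}\label{U}
Every finite dimensional $F$-algebra with $1$ embeds unitally in $U$. So does every locally finite division algebra of countable dimension over $F$.
\end{lem}

\begin{proof}
An algebra of dimension $d$ embeds in $M_d(F)$, and $d$ divides $n_d$.

For the second assertion, write the division algebra as the union of a chain of finite dimensional division algebras $\Delta_i$. Suppose $\Delta_i$ has been embedded in some $M_{n_j}(F)$. Increasing $j$, we may assume that $\dim\Delta_{i+1}$ divides $n_j$. Then $F^{n_j}$ can be made into a $\Delta_{i+1}$-module. The two resulting $\Delta_i$-module structures on $F^{n_j}$ have the same dimension, so they are isomorphic. After a conjugation, the embedding of $\Delta_{i+1}$ therefore extends that of $\Delta_i$. Now take the union.
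\end{proof}

\begin{thm}\label{main}
Let $F$ be any field, and let $\omega(n)\ge1$ tend to infinity. There is an $F$-algebra $A$ with $1$, generated by two elements, with the following properties.
\begin{enumerate}
\item $A$ is infinite dimensional and simple, with center $F$.
\item $M_q(A\otimes_FK)$ is algebraic over $K$ for every $q$ and every field extension $K/F$.
\item The growth of $A$ is at most $52\,n^2\omega(n)$. For $\omega(n)=1+\log n$, the GK dimension of $A$ is $2$.
\item Every finite dimensional $F$-algebra with $1$, and every locally finite division algebra of countable dimension over $F$, embeds unitally in $A$.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $A=A_1$ contains $U$, so it is infinite dimensional, and (4) follows from Lemma~\ref{U}. Properties (2) and (3) follow from Proposition~\ref{alg} and Remark~\ref{gap}.

Let $f\in R$ have nonzero image in $A$. By \eqref{deg}, for large $j$ the nonzero matrix $\Phi_j(f)$ has entries of degree at most $1$. By Lemma~\ref{hub}(2), some entry of $\Phi_{j+1}(f)$ is a nonzero scalar. This matrix therefore generates $M_{n_{j+1}}(R)$ as an ideal. Since $\Phi_{j+1}$ is surjective, $1\in RfR+I_{j+1}$. Thus $A$ is simple.

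Finally, suppose that the image of $f$ is central in $A$. Then $[f,x]$ and $[f,y]$ lie in some $I_j$. So $\Phi_j(f)$ is central in $M_{n_j}(R)$, whose center is $F$. Hence the image of $f$ in $A$ lies in $F$.
\end{proof}

For instance, the two division algebras which are shown in \cite{RS} to have no common overring that is a division algebra finite over its center are locally finite and of countable dimension over $\mathbb Q$. Both lie in the algebra $A$ constructed over $\mathbb Q$.

If $\Delta$ were a finitely generated, infinite dimensional algebraic division algebra over an uncountable center $F$, then by \cite{A} its scalar extension to the algebraic closure of $F$ would be a simple counterexample to the Kurosh problem. Theorem~\ref{main} shows that no contradiction can be obtained in this way. Our method does not produce such a $\Delta$, since \eqref{zero} depends on zero divisors. This leaves the question: does $\Delta$ exist?

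\end{document}
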